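\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\cZ{{\mathcal Z}}
\def\re{\operatorname{Re}}

\begin{document}
\title{Reeb Orbits, Positive Sasakian Geometry, and the Connectivity of Links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using families of holomorphic annuli in the K\"ahler cone, we prove that the Conley-Zehnder indices of closed Reeb orbits control the homotopy groups of a Sasakian manifold. If a contact manifold of Sasaki type with $b_1=0$ and torsion first Chern class has $\pi_j\neq 0$, then every contact form on it has a closed Reeb orbit of lower index at most $j$. Equivalently, the link of an $n$-dimensional isolated Fano cone singularity with minimal log discrepancy $a$ has $\pi_j=0$ for $j<2a-n+1$. The bound is attained for every $j$. As an application, a Fano manifold of dimension $m$ and index $r$ has the integral cohomology of projective space in degrees less than $2r-m$.
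\end{abstract}

\maketitle

\section{Introduction}
Two facts underlie much of the work on links of weighted homogeneous singularities. The first is topological: by theorems of Milnor and Hamm \cite{Mil,Ham}, the link of an $n$-dimensional isolated complete intersection singularity is $(n-2)$-connected. The second is dynamical: the contact structures of these links can be told apart by the indices of their closed Reeb orbits \cite{Ust,KvK}. Boyer, Macarini and van Koert \cite{BMvK} used such invariants to separate components of the moduli spaces of positive Sasakian structures and of Sasaki-Einstein metrics on a fixed manifold.

A general Sasakian manifold is not the link of a complete intersection, and arguments that count equations say little about it. The purpose of this paper is to show that the index of Reeb orbits can replace the number of equations. Thus the contact invariants restrict the underlying manifold itself.

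Let $(M,\cD)$ be a closed contact manifold with $b_1(M)=0$ and $c_1(\cD)$ torsion. A closed Reeb orbit $\gamma$, contractible or not, then has a rational Robbin-Salamon index. Its \emph{lower index} is
\[
\mu^-(\gamma)=\mu_{RS}(\gamma)-\tfrac12\dim\ker(P_\gamma-1),
\]
where $P_\gamma$ is the linearized return map on $\cD$. For a nondegenerate orbit this is the Conley-Zehnder index. Our main result is the following.

\begin{theorem}\label{main}
Let $(M,\cD)$ be a closed connected contact manifold of Sasaki type, of dimension at least $3$, with $b_1(M)=0$ and $c_1(\cD)$ torsion. If $\pi_j(M)\neq0$ for some $j\geq1$, then every contact form for $\cD$ has a closed Reeb orbit with $\mu^-(\gamma)\leq j$.
\end{theorem}

The bound is attained for every $j$, and the statement fails for contact structures that are merely Stein fillable; see Section \ref{exsec}.

McLean \cite{McL} identified the best possible lower bound for the indices on a link with the minimal discrepancy of the singularity. Through his theorem, Theorem \ref{main} becomes a statement about the K\"ahler cone, and this is what we prove. The terms are recalled in Section \ref{conesec}.

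\begin{theorem}\label{conethm}
Let $X$ be a klt cone of dimension $n\geq2$, smooth away from its vertex, with minimal log discrepancy $a$ at the vertex. Then its link $M$ satisfies
\[
\pi_j(M)=0\qquad\text{for all integers }1\leq j<2a-n+1 .
\]
\end{theorem}

No assumption is made on the embedding dimension of $X$. We list some consequences. The last one is phrased in terms of the invariant used in \cite{BMvK}.

\begin{corollary}\label{conecor}
Let $X$, $a$ and $M$ be as in Theorem \ref{conethm}.
\begin{enumerate}
\item If $a>n/2$, then $M$ is simply connected, $X$ is Gorenstein and $a$ is an integer.
\item If $a>(n+1)/2$, then $X$ is factorial.
\item If $a\geq n-1$, then $M$ is $(n-2)$-connected.
\item If $M$ has a Liouville filling $W$ with $c_1(W)$ torsion and $SH^{+,S^1}_d(W;\Q)=0$ for all $d\leq j$, then $M$ is $j$-connected.
\end{enumerate}
\end{corollary}

Following Shokurov \cite{Sho}, points with $a\geq n-1$ are expected to be smooth or hypersurface singularities. Part (3) shows that, for cones, the link has the connectivity which this predicts. For regular Sasakian structures we obtain a theorem on Fano manifolds.

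\begin{theorem}\label{fanothm}
Let $Z$ be a complex Fano manifold of dimension $m$ with $-K_Z=rH$ for a line bundle $H$ and an integer $r>0$. Then the map $Z\to\C\P^\infty$ classifying $H$ induces isomorphisms on $\pi_j$ and on $H^j(\,\cdot\,;\Z)$ for all $j<2r-m$.
\end{theorem}

The case $j=2$ contains Wi\'sniewski's theorem \cite{Wis}, conjectured by Mukai, that $r>m/2+1$ forces Picard number one. For higher $j$, the closest earlier results known to us are those of Barth and Larsen \cite{Bar,Lar}. They need a projective embedding of small codimension, or one with a small secant variety, cf.\ \cite{Zak}. In Theorem \ref{fanothm} the bundle $H$ is not assumed to have any sections.

The proof has two parts. In Section \ref{annsec} we pinch holomorphic annuli in $X$ to nodal curves. Sending the node to the vertex imposes at least $2a-n$ conditions, and a Lefschetz argument shows that the core loops of a family with fewer parameters are homologically trivial. The count is a version of the relation between arcs and discrepancies in \cite{EMY}. In Sections \ref{graftsec} and \ref{proofsec} we represent homotopy classes of $M$ by the core loops of such families. For this we graft many small rational curves onto a smooth map. The idea of grafting comes from Taubes \cite{Tau}, Donaldson \cite{Don} and Gournay \cite{Gou}. We need a version with parameters and a degenerating domain, which we prove in full.

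The first rational curve is supplied by a recent theorem of Zheng Xu \cite{Xu}. For Theorem \ref{fanothm}, the classical rational connectedness of Fano manifolds suffices.

\section{Sasakian Cones and the Minimal Index}\label{conesec}
We begin by fixing conventions. All varieties are complex, and $\dim M=2n-1\geq3$.

\begin{definition}
A {\bf cone} is a normal affine variety $X\subset\C^L$ of dimension $n$, invariant under an action $t\cdot x=(t^{w_1}x_1,\dots,t^{w_L}x_L)$ with positive integer weights, such that $X^*=X\setminus\{0\}$ is smooth. Its {\bf link} is the contact manifold $M=X\cap S^{2L-1}$.
\end{definition}

The link is a deformation retract of $X^*$. Every contact manifold of Sasaki type is such a link, because the Reeb field can be made quasi-regular without changing $\cD$ \cite[Chapter 7]{BG}.

Let $\beta:W\to X$ be a resolution that is an isomorphism over $X^*$, with $\beta^{-1}(0)=E=\bigcup E_j$ a simple normal crossing divisor. If $K_X$ is $\Q$-Cartier, write
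\[
K_W=\beta^*K_X+\sum_j(a_j-1)E_j .
\]
The cone is \emph{klt} if all $a_j>0$, and then $a=\min_ja_j$ is its \emph{minimal log discrepancy}. The klt cones, also called Fano cones, are those of positive Sasakian structures with $c_1(\cD)$ torsion. Their links have finite fundamental group \cite{BG}. Put
\[
\mu(M,\cD)=\sup_\eta\,\inf_\gamma\,\mu^-(\gamma),
\]
where $\eta$ runs over all contact forms and $\gamma$ over the closed Reeb orbits of $\eta$. In this normalization \cite[Theorem 1.1]{McL}, combined with \cite[Corollary 5.17]{BdFFU}, reads as follows.

\begin{theorem}[McLean]\label{mclean}
Let $X$ be a cone whose link has $b_1=0$ and $c_1(\cD)$ torsion. Then either $\mu(M,\cD)<3-n$, or $X$ is klt with $a\geq1$ and $\mu(M,\cD)=2a-n+1$.
\end{theorem}

Suppose that $\pi_j(M)\neq0$. In the first case $\mu(M,\cD)<1\leq j$. In the second case Theorem \ref{conethm} gives $\mu(M,\cD)\leq j$. The lower indices lie in a discrete set, so Theorem \ref{conethm} implies Theorem \ref{main}.

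\subsection{Rational curves}
A map $f:\P^1\to N$ to a smooth quasi-projective variety is \emph{very free} if $f^*TN$ is ample. A general deformation of such a map avoids any given subvariety of codimension two \cite[II.3.7]{Kol96}. Generic smoothness of the evaluation maps gives the following standard fact.
\begin{itemize}
\item[$(*)$] Given $y\in N$, for all $x$ outside a countable union of proper subvarieties every rational curve through $y$ and $x$ is very free.
\end{itemize}
We use Theorem 1.1 of \cite{Xu} in the form noted there after its statement.

\begin{theorem}[Xu]\label{xu}
The smooth locus of a klt Fano variety contains a very free rational curve.
\end{theorem}

In place of the orbifold $X^*/\C^*$ we work with the manifold
\[
N_X=\bigl(X^*\times(\C^2\setminus0)\bigr)/\C^*,
\]
where the coordinates $(e_0,e_1)$ on $\C^2$ have weight one. It fibers over $\P^1$, and we identify $X^*$ with the fiber over $[1:0]$. The fibers are quasi-affine, so a nonconstant $f:\P^1\to N_X$ has degree $d>0$ over $\P^1$. Its restriction to $\C$ lifts to a polynomial map $(v,e):\C\to X^*\times(\C^2\setminus0)$. The lift is unique up to a constant in $\C^*$, and $t^{-d}\cdot v(t)$ has a limit in $X^*$ as $t\to\infty$.

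\begin{lemma}\label{onecurve}
If $X$ is klt, then $N_X$ contains a very free rational curve.
\end{lemma}
\begin{proof}
The variety $X\times\C^2$ is klt, and $\C^*$ acts on it freely in codimension one. Hence $\operatorname{Proj}\C[X][e_0,e_1]$ is a klt Fano variety \cite[Proposition 42]{Kol04}. It contains $N_X$ with complement of codimension at least two. Now apply Theorem \ref{xu}.
\end{proof}

For a cone over a Fano manifold $Z$, one may instead lift a very free curve of $Z$, which exists by \cite[Chapters IV and V]{Kol96}.

\section{Holomorphic Annuli in the Cone}\label{annsec}
For $\lambda\in\C$ let $C_\lambda=\{t_1t_2=\lambda\}\subset\C^2$. A regular function on $C_\lambda$ is uniquely a sum
\begin{equation}\label{normalform}
P_0+P_1(t_1)+P_2(t_2),\qquad P_1(0)=P_2(0)=0,
\end{equation}
of a constant and two polynomials. Continuity of a family of such functions refers to $\lambda$ and to the coefficients.

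A \emph{ray} is a polynomial map $\gamma:\C\to X$ of the form $\gamma(t)=t^T\cdot x$, with $T\in\Q_{>0}$ and $x\in X^*$. An \emph{annulus asymptotic to} the rays $\gamma_i(t)=t^{T_i}\cdot x_i$, $i=1,2$, is a regular map $u:C_\lambda\to X^*$ such that $t_i^{-T_i}\cdot u\to x_i$ as $t_i\to+\infty$. Its \emph{core loop} is its restriction to the circle $|t_1|=|t_2|$, parametrized by $\arg t_1$. This is a point of the free loop space $\Lambda X^*$, and it is a constant loop when $\lambda=0$.

\begin{definition}
An {\bf admissible family} over the disk $D^k$ is a continuous family of annuli $u_q$, $q\in D^k$, asymptotic to two fixed rays, such that
\begin{itemize}
\item $\lambda(q)=|\lambda(q)|e^{i\theta(q)}$ for a continuous real function $\theta$;
\item $\lambda(q)=0$ for $q\in\partial D^k$.
\end{itemize}
For $k=0$ this is a single annulus. The core loops define a map $(D^k,\partial D^k)\to(\Lambda X^*,X^*)$.
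\end{definition}

The aim of this section is to prove

\begin{proposition}\label{lefschetz}
Let $X$ be a klt cone and let $0\leq k<\min(2a-n,\,a-1)$. Then the core loops of any admissible family over $D^k$ represent zero in $H_k(\Lambda X^*,X^*;\F)$, for every field $\F$.
\end{proposition}

Note that the hypothesis implies $a>1$.

\subsection{A finite dimensional model}
Fix the rays $\gamma_1,\gamma_2$, and put $A_\lambda=C_\lambda\cap\{|t_1|,|t_2|\leq1\}$. A general linear map $\pi:\C^L\to\C^n$ restricts to a map on $X$ which is \'etale at $\gamma_i(t)$ for all but finitely many $t$. After composing $\pi$ with an element of $\C^*$, we may assume this for all $|t|=1$.

Let $\Omega$ be a generator of $IK_X$ for some integer $I>0$, and define a regular function $J$ on $X$ by $(\pi^*dx_1\wedge\dots\wedge \pi^*dx_n)^{\otimes I}=J\Omega$. Let $Im_i$ be the number of zeros of $J\circ\gamma_i$ in the unit disk. Choose an integer $D$ larger than $m_1+m_2+a$ and than all $T_iw_j$. Let $V$ be the space of $\C^n$-valued sums \eqref{normalform} of degree at most $D$, and set
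\[
\chi=n(2D+1)-m_1-m_2 .
\]

Consider $(\lambda,P)\in\C\times V$ near $o=(0,\pi\gamma_1(t_1)+\pi\gamma_2(t_2))$. Along the boundary circle $|t_i|=1$ of $A_\lambda$, the map $P$ has a unique lift to $X$ close to $\gamma_i$. Write it as a Laurent series $\sum_\nu c^i_\nu t_i^\nu$. The coefficients are holomorphic in $(\lambda,P)$. Let $\cN$ be the analytic subset of a small neighborhood of $o$ defined by
\[
c^1_{-\nu}=\lambda^\nu c^2_\nu,\qquad c^2_{-\nu}=\lambda^\nu c^1_\nu\qquad(\nu\geq0).
\]
These equations say that the two lifts are the boundary values of a holomorphic map $u:A_\lambda\to X$ with $\pi u=P$. We regard $\cN$ as a family of such maps. Those that meet the vertex form a closed analytic subset, because the boundary circles avoid it. Let $\cN^\circ$ be the complement of this subset, and put
\[
\cN_0=\cN\cap\{\lambda=0\},\qquad \cZ=\cN_0\setminus\cN^\circ .
\]

\begin{lemma}\label{interp}
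Let $\cE\subset\cO^n$ be a subsheaf of finite colength $\ell$ on $A_\lambda$. Then the image of $V$ in $\Gamma(\cO^n/\cE)$ has dimension at least $\min(\ell,D)$. The same holds on a disk for polynomials of degree at most $D$.
\end{lemma}
\begin{proof}
Consider the images of the polynomials of degree at most $0,1,2,\dots$. If two consecutive images agree, they form a submodule containing the constants, which is everything. So the images increase strictly until they are everything.
\end{proof}

\begin{lemma}\label{dimlem}
The set $\cN^\circ$ is a manifold, and $\lambda:\cN^\circ\to\C$ is a submersion with fibers of dimension $\chi$. Moreover,
\[
\dim\cZ\leq\chi-\min(2a-n,\,a-1).
\]
\end{lemma}
\begin{proof}
By the argument principle, $J\circ u$ has $I(m_1+m_2)$ zeros for every $u\in\cN$. When $\lambda=0$, there are $Im_i$ of them on the $i$-th disk.

Let $u\in\cN^\circ$. The graph of $u$ has a Stein neighborhood, so near the graph there is a holomorphic retraction of $\C^L$ onto $X^*$ depending holomorphically on $(t_1,t_2)$ \cite[Chapter 3]{For}. Hence the nearby holomorphic maps $A_\lambda\to X^*$, given by absolutely convergent series \eqref{normalform}, form a Banach manifold. It submerses onto the $\lambda$-plane, with vertical tangent space $\Gamma(u^*TX)$. The differential of $\pi$ embeds $u^*TX$ in $\cO^n$ with colength $m_1+m_2$. By Lemma \ref{interp} the condition $\pi u\in V$ is transverse, which proves the first assertion.

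Now take an irreducible component of $\cZ$. Near a general point of it, the lifts $\tilde u_i$ of the two disks to $W$ vary holomorphically, since the indeterminacy locus of the lifted family has codimension two. Their orders of contact with the $E_j$ at $t_i=0$ are constant there. The Jacobian of $\pi\beta$ has divisor
\[
\tfrac1I\beta^*\operatorname{div}J+\sum_j(a_j-1)E_j ,
\]
and all $a_j>1$. There are two cases.

Suppose that the node maps to the vertex. Let $\cE_i$ be the sheaf of sections of $\tilde u_i^*TW$ that lie in $\tilde u_i^*TW(-\log E)$ near $t_i=0$. A tangent vector to the component gives a section of each $\cE_i$. The map $d(\pi\beta)$ embeds $\cE_i$ in $\cO^n$ with colength at least
\[
m_i+\sum_ja_j\operatorname{ord}_0(\tilde u_i^*E_j)\geq m_i+a .
\]
By Lemma \ref{interp}, the dimension is at most $\sum_i\bigl(n(D+1)-m_i-a\bigr)=\chi-(2a-n)$.

Otherwise the two lifts form a map $\tilde u:A_0\to W$, which meets $E$. Tangent vectors give sections of $\tilde u^*TW$. This sheaf has colength at least $m_1+m_2+a-1$ in $\cO^n$, so the dimension is at most $\chi-(a-1)$.
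\end{proof}

\subsection{Nearby cycles}
The space $\cN$ may be very singular along $\cZ$, so a general position argument is not available. We use nearby cycles instead; see \cite[Section 5.2]{Dim} for the exactness properties quoted below.

\begin{proof}[Proof of Proposition \ref{lefschetz}]
Put
\[
\widetilde\cN=\{(u,\theta)\in\cN^\circ\times\R\ :\ \lambda(u)\in\R_{\geq0}e^{i\theta}\},
\]
and let $p:\widetilde\cN\to\cN$ be the projection. By Lemma \ref{dimlem}, $\widetilde\cN$ is a manifold with boundary $(\cN_0\setminus\cZ)\times\R$. Its interior is the infinite cyclic cover of $\cN^\circ\setminus\cN_0$ defined by $\lambda$. Hence $\Psi=(Rp_*\F)|_{\cN_0}$ is the complex of nearby cycles, with respect to $\lambda$, of the derived direct image of $\F$ under $\cN^\circ\subset\cN$.

Direct image under an open embedding is left exact for the perverse $t$-structure, and the shifted nearby cycle functor is exact. Therefore $\Psi[\chi]\in{}^pD^{\geq0}$. The same then holds for $\iota^!\Psi[\chi]$, where $\iota:\cZ\to\cN_0$ is the inclusion. So the cohomology sheaves of $\iota^!\Psi$ vanish in degrees less than $\chi-\dim\cZ$, and in particular in degree $k$.

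Restriction to $\partial\widetilde\cN$ maps $\Psi$ to the derived direct image of $\F$ under $\cN_0\setminus\cZ\subset\cN_0$. This map is an isomorphism off $\cZ$, so its homotopy fiber is $\iota_*\iota^!\Psi$. Taking stalks at $o$, we obtain
\begin{equation}\label{vanish}
\varinjlim_{B\ni o}H^k\bigl(p^{-1}B,\ p^{-1}B\cap\partial\widetilde\cN;\F\bigr)=0 ,
\end{equation}
where $B$ runs over the neighborhoods of $o$ in $\cN$.

The core loop defines a map $(\widetilde\cN,\partial\widetilde\cN)\to(\Lambda X^*,X^*)$. Let $c\in H^k(\Lambda X^*,X^*;\F)$. By \eqref{vanish}, the pull-back of $c$ vanishes over some $B$. Given an admissible family and $0<s\leq1$, put
\[
u_q^s(t_1,t_2)=s\cdot u_q(s^{-1/T_1}t_1,\,s^{-1/T_2}t_2).
\]
These are admissible families with the same rays and the same function $\theta$. As $s\to0$ they converge, uniformly in $q$, to the pair of rays. So for small $s$ the map $q\mapsto(u^s_q,\theta(q))$ takes $D^k$ into $p^{-1}B$, and takes $\partial D^k$ into the boundary. Hence $c$ vanishes on the core loops of the family. Since $c$ was arbitrary, the proposition follows.
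\end{proof}

\section{Grafting Rational Curves}\label{graftsec}
In this section $N$ is a smooth connected quasi-projective variety that contains a very free rational curve.

\subsection{Bubbles and sprays}
A \emph{bubble} at $y\in N$ is a very free map $b:\P^1\to N$ with $b(\infty)=y$ and $db(\infty)=0$. Any very free curve through $y$ gives one after a double cover. Since $H^1(b^*TN(-2\infty))=0$, the bubbles form a manifold $\cB$, and $\mathrm{ev}:\cB\to N$, $b\mapsto b(\infty)$, is a submersion.

A \emph{spray} at $y$ is a map $\phi=\Phi\circ\Pi$, defined on a neighborhood of the closed unit ball of $\C^l$. Here $\Pi:\C^l\to T_yN$ is a linear surjection, and $\Phi:(T_yN,0)\to(N,y)$ is a holomorphic chart with $d\Phi_0=\mathrm{id}$. We write $\Pi^+$ for the right inverse of $\Pi$ with image $(\ker\Pi)^\perp$.

For $l$ large, sprays can be chosen to depend smoothly on $y$ over any compact set, and given choices can be patched. Indeed, convex combinations of the maps $\Phi^{-1}$ are charts near $y$, the space of surjections is highly connected, and $\Pi$ may be scaled down.

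The next lemma says that a bubble can absorb any small simple pole.

\begin{lemma}\label{local}
Let $b$ be a bubble and $\phi$ a spray at $y$. There is $\delta>0$ with the following property. For every holomorphic $g:\{|w|<2\}\to\C^l$ and every $v\in\C^l$ with $\sup|g|,|v|<\delta$, there is a function $T=T(g,v)$ on $\{|w|\geq1\}$ such that
\begin{itemize}
\item $T$ is continuous, holomorphic for $|w|>1$, and $|T(w)|\leq\frac14|w|^{-2}$;
\item $\phi(g(w)+v/w+T(w))$ extends from $1\leq|w|<2$ to a nonconstant holomorphic map $\{|w|<2\}\to N$.
\end{itemize}
The function $T$ depends holomorphically on $(g,v)$. For $(b,\phi)$ in a compact family, $\delta$ is uniform and $T$ depends continuously on $(b,\phi)$.
\end{lemma}
\begin{proof}
Replace $b(w)$ by $b(Rw)$ with $R$ large. Then $b_0=\Phi^{-1}b$ is defined for $|w|\geq1$, satisfies $|\Pi^+b_0|\leq\frac18$, and is $O(w^{-2})$.

The H\"older continuous holomorphic maps $f:\{|w|\leq1\}\to N$ near $b$ form a complex Banach manifold. Split the Fourier series of $\Phi^{-1}f$ on the unit circle by degree, as $f^{\geq-1}+f^{\leq-2}$. The holomorphic map $f\mapsto f^{\geq-1}$ sends $b$ to $0$. By the Mayer-Vietoris sequence, its differential at $b$ has kernel $H^0(b^*TN(-2\infty))$ and cokernel $H^1(b^*TN(-2\infty))=0$.

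By the implicit function theorem, there is a unique $f$ near $b$ such that $f^{\geq-1}=\Pi(g+v/w)$ and $f^{\leq-2}-b_0$ is $L^2$-orthogonal to this kernel. Put $T=\Pi^+f^{\leq-2}$. The bound on $T$ follows from the Schwarz lemma. The dependence on parameters follows from uniqueness.
\end{proof}

\subsection{The gluing theorem}
Let $\cC=\C/2\pi i\Z$, compactified to $\P^1$ by $t=e^z$. Let $Q=\{|\re z|\leq R_0\}$ be a band. We consider the following data, depending continuously on a parameter $q$ in a compact space $K$.
\begin{enumerate}
\item[(G1)] A map $u:\cC\to N$ and sprays $\phi_z$ at $u(z)$, smooth in $z$ and continuous in $q$ in the $C^1$ topology. Outside $Q$, the spray $\phi_z$ is holomorphic in $z$ and extends over the two ends.
\item[(G2)] For each $\epsilon$ in a sequence tending to $0$, finitely many points $z_i\in\cC$ and bubbles $b_i$ at $u(z_i)$. The points have mutual distance at least $\epsilon$, and every point of $Q$ is within $C\epsilon$ of one of them.
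\end{enumerate}
We require $C$ to be independent of $\epsilon$ and $q$, and the $z_i$ and $b_i$ to stay in fixed compact sets.

\begin{proposition}\label{glue}
For small $\epsilon$ there are holomorphic maps $f:\P^1\to N$, continuous in $q$, with the following properties. The map $f$ agrees with $u$ at the two ends, is nonconstant near each $z_i$, and is $O(\epsilon^{1/2})$-close to $u$ at distance at least $\epsilon/2$ from the points $z_i$.
\end{proposition}

\begin{proof}
Put $\rho=\epsilon^{3/2}$, and near $z_i$ use the coordinate $w=(z-z_i)/\rho$. Precompose $z\mapsto\phi_z$ with a map that collapses each disk $|w|\leq2$ to its center, is the identity outside the disks $|w|\leq3$, and has derivative bounded independently of $\epsilon$. A map $z\mapsto\phi_z(\xi(z))$ is holomorphic provided that
\begin{equation}\label{dbar}
\partial_{\bar z}\xi=h(z,\xi),\qquad h(z,\xi)=-\Pi_z^+(d\Phi_z)^{-1}(\partial_{\bar z}\phi_z)(\xi).
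\end{equation}
The function $h$ is holomorphic in $\xi$ and is bounded for $|\xi|\leq1$, uniformly in $\epsilon$ and $q$. It vanishes on the disks $|w|\leq2$, and it is supported within $C\epsilon$ of the points $z_i$. Choose continuous functions $\omega_i\geq0$, supported within $2C\epsilon$ of $z_i$ and continuous in $q$, with $\sum\omega_i=1$ on the support of $h$. Let $\kappa(z)=\frac12\coth(z/2)$, so that $\kappa/\pi$ is a fundamental solution of $\partial_{\bar z}$ on $\cC$.

We solve \eqref{dbar} by a fixed point argument. The unknowns are a bounded continuous function $\psi:\cC\to\C^l$ and pairs $(g_i,v_i)$ as in Lemma \ref{local}. They range over the ball of radius $\delta<\frac14$ for the supremum norm. Given them, put $T_i=T(g_i,v_i)$, and define outside the disks $|w|<1$
\[
\widehat T_i(z)=\sum_{\nu\in\Z}T_i\Bigl(\frac{z-z_i+2\pi i\nu}{\rho}\Bigr),\qquad \xi=\psi+\sum_i\widehat T_i,\qquad \sigma=h(\cdot,\xi).
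\]
Extend $\sigma$ by zero. The new unknowns are
\begin{align*}
v_i'&=-\frac1{\pi\rho}\int\omega_i\sigma,\\
\psi'(z)&=\frac1\pi\sum_i\int\bigl(\kappa(z-\zeta)-\kappa(z-z_i)\bigr)\,\omega_i(\zeta)\sigma(\zeta)\,dA(\zeta),\\
g_i'(w)&=\Bigl(\psi'+\sum_j\widehat T_j\Bigr)(z_i+\rho w)-\frac{v_i'}w-T_i(w).
\end{align*}
Away from the points $z_i$ we have $\partial_{\bar z}\psi'=\sigma$. The principal part of $\psi'$ at $z_i$ is $v_i'/w$, so $g_i'$ extends holomorphically to $|w|<2$. The values of $\psi$ in the disks $|w|<1$ are never used, and we cut $\psi'$ off there to make it bounded.

We now estimate these quantities. Let $\varpi(z)=|\sinh(z/2)|^{-2}=4|\kappa'(z)|$. The points $z_i$ are $\epsilon$-separated, so for every $z$
\begin{equation}\label{latticesum}
\sum_{|z-z_i|\geq\epsilon/3}\varpi(z-z_i)=O\bigl(\epsilon^{-2}\log(1/\epsilon)\bigr).
\end{equation}
The function $\widehat T_i$ tends to zero at both ends. By Lemma \ref{local} and the Schwarz lemma it is $O(\epsilon^3\varpi(z-z_i))$. Near $z_i$ it differs from $T_i$ by $O(\epsilon^3)$. Hence $|\xi|<1$ for small $\epsilon$, and $\sigma$ is defined and uniformly bounded. It follows that
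\[
v_i'=O(\epsilon^2/\rho)=O(\epsilon^{1/2}).
\]
The $i$-th summand of $\psi'$ is $O(\epsilon^3\varpi(z-z_i))$ when $|z-z_i|\geq4C\epsilon$. For a given $z$ there are only boundedly many other summands. Outside the disks $|w|<1$, each of these is $O(\epsilon+\epsilon^2/\rho)$. By \eqref{latticesum}, $\psi'=O(\epsilon^{1/2})$. The maximum principle then gives $g_i'=O(\epsilon^{1/2})$.

Thus $(\psi,g_i,v_i)\mapsto(\psi',g_i',v_i')$ is a holomorphic map from the ball of radius $\delta$ into a ball of radius $O(\epsilon^{1/2})$. By the Cauchy estimates, for small $\epsilon$ it is a contraction of the ball of radius $\delta/2$, uniformly in $q$. So it has a fixed point, which depends continuously on $q$.

At the fixed point, $\xi$ solves \eqref{dbar}. Near $z_i$ it equals $g_i+v_i/w+T_i$, so $f=\phi_z(\xi)$ extends over the disks by Lemma \ref{local}. Since $\xi$ tends to zero at both ends, $f$ extends to $\P^1$ with the required end values. The estimates above give the closeness to $u$.
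\end{proof}

We also need to pinch the circle $\re z=0$. Let $\overline C_\lambda$ be the closure of $C_\lambda$ in $\P^1\times\P^1$, and identify $\cC$ with $C_1$ by $(t_1,t_2)=(e^z,e^{-z})$.

\begin{lemma}\label{pinch}
Suppose that, for $q$ in a closed subset $K_0\subset K$, the spray $\phi_z$ is constant on $|\re z|\leq1$ and all $|\re z_i|\geq\epsilon$. Then the family $f$ over $K_0$ extends to a continuous family of holomorphic maps $\overline C_\lambda\to N$, for $(q,\lambda)\in K_0\times[0,1]$. These maps have the same end values, are nonconstant on each component, and are $O(\epsilon^{1/2})$-close to $u(0)$ on the core circle.
\end{lemma}
\begin{proof}
Place the data of the right half cylinder on $|t_1|\geq1$ and those of the left half on $|t_2|\geq1$. Extend the spray by the constant in between. For $\lambda>0$ this inserts a cylinder of length $-\log\lambda$, and the estimates above are unchanged.

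The function $\psi$ is needed only on the two original halves, so the space of unknowns does not depend on $\lambda$. If $z_i$ lies in the right half, then $\widehat T_i$ and the $i$-th summand of $\psi'$ are functions of $t_1$ alone, and they vanish at $t_1=0$ and $t_1=\infty$. The same holds for the left half and $t_2$. Hence the contraction, its fixed point and the map $f$ extend continuously to $\lambda=0$.
\end{proof}

\subsection{Moving bubbles}
To apply Proposition \ref{glue} in families, we need bubbles at all points and a way to transport them. Both come from the proposition itself.

\begin{lemma}\label{everypoint}
There is a bubble at every point of $N$.
\end{lemma}
\begin{proof}
The union $U$ of all very free rational curves is Zariski open and nonempty. An irreducible family of very free curves through one point dominates $U$. The evaluation map of this family is trivial on fundamental groups, and a dominant map has image of finite index. So $\pi_1(U)$ is finite.

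Let $y\in N$. Choose a holomorphic disk $\alpha$ with $\alpha(0)=y$ and all other points in $U$. After replacing $\alpha(t)$ by some $\alpha(t^d)$, its boundary is null-homotopic in $U$. Let $x\in U$ be as in $(*)$. There is a smooth map $u:\cC\to U$ which equals $\alpha(e^z)$ for $\re z\ll0$ and equals $x$ for $\re z\gg0$.

Near the negative end take for $\phi_z$ the translates of one spray in a coordinate chart at $y$. Near the positive end take a constant spray. Since $u(Q)$ is compact in $U$, data (G2) exist. Proposition \ref{glue} gives a rational curve through $y$ and $x$, which is very free by $(*)$.
\end{proof}

\begin{lemma}\label{path}
Let $c:[0,1]\to N$ be a smooth path. There are continuous maps $\tau:[0,1]\to[0,1]$ and $b:[0,1]\to\cB$ with $\tau(0)=0$, $\tau(1)=1$ and $\mathrm{ev}\circ b=c\circ\tau$.
\end{lemma}
\begin{proof}
Extend $c$ to $\R$ so that it is constant near each end, with end values forming a pair as in $(*)$. Trivialize $c^*TN$, and choose a compactly supported smooth function $\vartheta$ equal to $1$ on $[0,1]$. For $q$ in a small closed ball $K\subset\C^{\dim N}$, put
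\[
u_q(s+i\theta)=\Phi_{c(s)}(\vartheta(s)q).
\]
For the $z_i$ take a square grid of mesh $\epsilon$ in $Q$, at distance $\epsilon/2$ from the real axis. By Lemma \ref{everypoint}, if $K$ is small then finitely many local sections of $\mathrm{ev}$ provide bubbles $b_i$ that are continuous in $q$.

Proposition \ref{glue} gives curves $f_q$, which are very free by $(*)$. The map $(s,q)\mapsto\Phi_{c(s)}^{-1}(f_q(s))$ on $[0,1]\times K$ is uniformly close to $(s,q)\mapsto q$. By the continuation principle of degree theory, its zero set has a connected component that meets both $s=0$ and $s=1$.

In the coordinate $t=e^z$, each zero gives the bubble $w\mapsto f_q(e^s+w^{-2})$ at $c(s)$. So the manifold with boundary $\{(s,b)\in[0,1]\times\cB:\mathrm{ev}(b)=c(s)\}$ has a component that meets $s=0$ and $s=1$. This component is path connected.
\end{proof}

\section{Annuli Representing Homotopy Classes}\label{proofsec}
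Let $X$ be a klt cone. By Lemma \ref{onecurve}, the results of Section \ref{graftsec} apply to $N_X$.

\subsection{The fundamental group}
Here we smooth an equivariant comb, a construction due to Koll\'ar, cf.\ \cite{TZ}.

\begin{proposition}\label{pione}
If $\pi_1(X^*)\neq1$, there is an annulus whose core loop is not contractible.
\end{proposition}
\begin{proof}
The universal cover of $X^*$ is finite, so it is $Y^*$ for a klt cone $Y$. The action on $Y$ lifts a power of the action on $X$ and commutes with the deck group. Let $g$ be a deck transformation of prime order. The variety $Y^*/\C^*$ has $\chi(\cO)=1$ by Kawamata-Viehweg vanishing, so $g$ cannot act freely on it. Thus $gx=\zeta\cdot x$ for some $x\in Y^*$ and some root of unity $\zeta$.

Let $m$ be a common multiple of the orders of $g$ and $\zeta$, and let $\omega=e^{2\pi i/m}$. The automorphism $g'=\zeta^{-1}\cdot g$ of $Y$ acts on $N_Y$ through the first factor and fixes $x$. By Lemma \ref{everypoint} there is a very free curve $b$ through $x$. Map $\P^1$ constantly to $x$, and attach the curve $(g')^\nu b$ at each of the points $\omega^\nu$ and $2\omega^\nu$.

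The domain of this comb is the central fiber of a $\Z_m$-equivariant blow-up of $\P^1\times\C$. The pull-back of $TN_Y$ to the comb, twisted down by the point $0$, has no $H^1$. So the relative space of maps sending $0$ to $x$ is smooth over $\C$ at the comb, and so is its $\Z_m$-fixed locus. We obtain $f:\P^1\to N_Y$ of degree $d\geq2m$ with $f(0)=x$ and $f(\omega t)=g'f(t)$.

Let $(v,e)$ be the polynomial lift of $f$ with value $(x,(1,0))$ at $0$. By uniqueness, $v(\omega t)=g'v(t)$. Choose an integer $1\leq T\leq m$ with $\omega^{-T}=\zeta$, and put $\tilde u(t)=t^{-T}\cdot v(t)$. Then $\tilde u(\omega t)=g\tilde u(t)$. So $\tilde u$ descends to a regular map $\C^*\to X^*$ in the variable $t^m$, whose core loop has monodromy $g$. Since $0<T<d$, both ends are asymptotic to rays.
\end{proof}

\subsection{Higher homotopy groups}
Let $k\geq1$ and $x\in X^*$. We represent an element of $\pi_{k+1}(X^*,x)$ by a smooth family of loops $F(q,\cdot)$, $q\in D^k$, which are based at $x$ and are constant for $q\in\partial D^k$.

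\begin{proposition}\label{higher}
There is an admissible family over $D^k$ whose core loops are homotopic to $F$ as maps $(D^k,\partial D^k)\to(\Lambda X^*,X^*)$.
\end{proposition}
\begin{proof}
Fix $q_*\in\partial D^k$ and a smooth function $\vartheta:\R\to[0,1]$ that equals $1$ for $|s|\leq1$ and $0$ for $|s|\geq2$. Define maps $\cC\to X^*\subset N_X$ by
\[
u_q(s+i\theta)=F\bigl(q_*+\vartheta(s)(q-q_*),\theta\bigr).
\]
They equal $x$ outside $Q=\{|\re z|\leq2\}$. For $q\in\partial D^k$ they also equal $x$ on $|\re z|\leq1$. Sprays that depend only on the point $u_q(z)$ give (G1).

\smallskip
\emph{Step 1: choosing the bubbles.} The map $\mathrm{ev}$ need not have a global section. We therefore let the points $z_i$ move, and park them outside $Q$ when they are not needed.

Let $q_0\in D^k$ and $z_0\in Q$ with $\re z_0\geq0$. Apply Lemma \ref{path} to the path $s\mapsto u_{q_0}(z_0+3s)$, obtaining $\tau$ and $b$. Choose local sections of $\mathrm{ev}$ through the points $b(\varsigma)$, continuously in $\varsigma\in[0,1]$. For $(q,z)$ in a small neighborhood $O\times\Delta$ of $(q_0,z_0)$, they give bubbles $b(\varsigma,q,z)$ at $u_q(z+3\tau(\varsigma))$. For $\varsigma=1$ this point is $x$, so $b(1,q,z)=b(1)$.

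Cover $D^k\times\{0\leq\re z\leq2\}$ by finitely many open sets $O'_\nu\times\Delta'_\nu$, $\nu=1,\dots,\nu_0$, each relatively compact in such a neighborhood $O_\nu\times\Delta_\nu$. Choose continuous functions $\varsigma_\nu:D^k\to[0,1]$, equal to $0$ on $O'_\nu$ and to $1$ outside a compact subset of $O_\nu$. Let $2\pi/\epsilon$ be a multiple of $\nu_0$. For every lattice point
\[
z=\epsilon(j_1+ij_2)\in\Delta_\nu,\qquad j_1\geq1,\quad j_2\equiv\nu\pmod{\nu_0},
\]
take the point $z+3\tau_\nu(\varsigma_\nu(q))$ with the bubble $b_\nu(\varsigma_\nu(q),q,z)$. Both extend continuously, as constants, to $q\notin O_\nu$.

Different values of $\nu$ use different rows of the lattice, and each row moves rigidly. So the points stay $\epsilon$-separated, and their real parts are at least $\epsilon$. For each $q$, the points belonging to those $\nu$ with $q\in O'_\nu$ are $C\epsilon$-dense in the right half of $Q$, with $C$ depending only on $\nu_0$. Treating the left half symmetrically, we obtain (G2).

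Apply Proposition \ref{glue} with $K=D^k$, and Lemma \ref{pinch} with $K_0=\partial D^k$. The union of $D^k$ with the collar $\partial D^k\times[0,1]$ is again a disk, which we rename $D^k$. We get a continuous family of holomorphic maps $f_q:\overline C_{\lambda(q)}\to N_X$, with $\lambda\in[0,1]$ and $\lambda=0$ on the boundary. Both ends map to $x$. The core loops are uniformly close to $F$, extended by constant loops over the collar.

\smallskip
\emph{Step 2: lifting to the cone.} Where $e_0\neq0$, write $f_q=[\bar f_q,(1,e_1)]$ with $\bar f_q\in X^*$. The zeros of $e_0\circ f_q$ avoid the core circle and the two ends. Let them be $t_1=\alpha_1,\dots,\alpha_{d_1}$ on one side of the core circle and $t_2=\beta_1,\dots,\beta_{d_2}$ on the other, counted with multiplicity. The numbers $d_i$ do not depend on $q$. They are positive, since for $\lambda=0$ both components are nonconstant. Put
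\[
G_q=\prod_j(t_1-\alpha_j)\prod_j(t_2-\beta_j),\qquad \hat u_q=G_q\cdot\bar f_q .
\]
On $C_\lambda$ the function $G_q$ has the same divisor as $e_0\circ f_q$. So $\hat u_q$ is the first component of a lift of $f_q$, and hence is a regular map $C_\lambda\to X^*$. It is continuous in $q$. As $t_i\to\infty$ it is asymptotic to $c_i(q)t_i^{d_i}\cdot x$, for continuous functions $c_i:D^k\to\C^*$.

On the core circles $G_q$ has winding number zero, so it has a logarithm there that is continuous in $q$. Hence the core loops of $\hat u_q$ are homotopic, as maps of pairs, to those of $\bar f_q$, and so to $F$.

Finally, choose continuous logarithms of the $c_i$, and take $c_i^{1/d_i}t_i$ as new coordinates. The rays become $t^{d_i}\cdot x$ for all $q$. The core loops change by a homotopy, and $\lambda$ is multiplied by a function with a continuous argument. The resulting family is admissible.
\end{proof}

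\begin{proof}[Proof of Theorem \ref{conethm}]
Let $j\geq1$ be the least integer with $\pi_j(M)\neq0$, and suppose that $j<2a-n+1$.

Assume first that also $j<a$, so that Proposition \ref{lefschetz} applies to $k=j-1$. If $j=1$, the annulus of Proposition \ref{pione} gives a nonzero class in $H_0(\Lambda X^*,X^*;\F)$, a contradiction. If $j\geq2$, then $\pi_j(X^*)=H_j(X^*;\Z)$ is finitely generated and nonzero. So some element $F$ has nonzero image in $H_j(X^*;\F_p)$ for a prime $p$. Sweeping out loops defines a homomorphism
\[
H_{j-1}(\Lambda X^*,X^*;\F_p)\longrightarrow H_j(X^*;\F_p),
\]
which sends the family of loops $F$ to this image, up to sign. Thus the family of Proposition \ref{higher} contradicts Proposition \ref{lefschetz}.

In the remaining case $a\leq j<2a-n+1$. Then $a>n-1$, so $j\geq n$. By Poincar\'e duality $M$ is a homotopy sphere, and $j=2n-1$. But $a\leq n$ by \cite{LZ2}, see also \cite{Lan}. This gives $j<n+1\leq2n-1$, again a contradiction.
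\end{proof}

As explained in Section \ref{conesec}, this also proves Theorem \ref{main}.

\section{Applications and Examples}\label{exsec}

\subsection{Cones and Fano manifolds}
\begin{proof}[Proof of Corollary \ref{conecor}]
In (1), Theorem \ref{conethm} gives $\pi_1(X^*)=1$. So the index one cover of $X$ is trivial, $K_X$ is Cartier, and the $a_j$ are integers. Klt singularities are Cohen-Macaulay, so $X$ is Gorenstein. In (2), the link is $2$-connected, and the class group of a rational cone singularity embeds in $H^2(M;\Z)$ \cite{Fle}. Part (3) is immediate. For (4), Li and Zhou \cite[Theorem 1.4]{LZ1} show that the least degree in which $SH^{+,S^1}(W;\Q)$ is nonzero equals $2a-n+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fanothm}]
Let $X=\operatorname{Spec}\bigoplus_{k\geq0}H^0(Z,kH)$. The total space of $H^{-1}$ resolves $X$, with one exceptional divisor, of log discrepancy $r$. So $n=m+1$, $a=r$ and $2a-n+1=2r-m$. The link is the homotopy fiber of $Z\to\C\P^\infty$. By Theorem \ref{conethm} this map is $(2r-m)$-connected, which gives both assertions.
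\end{proof}

\subsection{Sharpness}
In each row of the following table, $M$ is the link of the cone over $(Z,H)$ with $-K_Z=rH$, and $\mu=\mu(M,\cD)=2r-\dim Z$. In every case $\pi_\mu(M)\neq0$, so the bound in Theorem \ref{main} is attained.
\begin{center}
\begin{tabular}{|l|c|c|c|}
\hline
$Z$ & $\dim Z$ & $r$ & $\mu$\\ \hline
$\P^{n-1}$ with $H=\cO(2)$ & $n-1$ & $n/2$ & $1$\\
$\P^k\times\P^k$ & $2k$ & $k+1$ & $2$\\
$\mathrm{Gr}(2,k)$, $k\geq4$ & $2k-4$ & $k$ & $4$\\
spinor tenfold & $10$ & $8$ & $6$\\
Cayley plane & $16$ & $12$ & $8$\\
quadric $Q^{j}$, $j\geq2$ & $j$ & $j$ & $j$\\ \hline
\end{tabular}
\end{center}
In the first row $M=\R\P^{2n-1}$. In the next four rows $b_\mu(Z)=2$ and $b_{\mu-2}(Z)=1$, so $b_\mu(M)\neq0$ by the Gysin sequence. In the last row $M$ is the Brieskorn manifold $L(2,\dots,2)=V_2(\R^{j+2})$, whose first nonzero homotopy group is $\pi_j$. The first two rows also show that the inequalities in Corollary \ref{conecor} (1) and (2) must be strict.

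\subsection{An obstruction to Sasaki type}
Theorem \ref{main} can exclude a contact structure on a manifold that does carry Sasakian structures.

\begin{example}
Let $M$ be the hypersurface $\frac12|p|^2+\pi|z|^2=1$ in $T^*S^2\times\C^l$. It is diffeomorphic to $S^2\times S^{2l+1}$, and its contact structure is Stein fillable with $c_1=0$. Every closed orbit of the Hamiltonian flow on $M$ has period at least $1$. The factor $\C^l$ therefore contributes at least $2l$ to its mean index, and the geodesic flow contributes a nonnegative amount. Since $n=l+2$, we get
\[
\mu^-(\gamma)\geq2l-(n-1)=l-1 .
\]
As $\pi_2(M)\neq0$, this contact structure is not of Sasaki type for $l\geq4$. The manifold itself is Sasakian, being the circle bundle of $\cO(2,1)$ over $\P^1\times\P^l$.
\end{example}

\begin{remark}
It is natural to ask whether Theorem \ref{conethm} holds for all isolated klt singularities. Lemma \ref{dimlem} and the vanishing \eqref{vanish} are local and do not use the $\C^*$-action. Our construction of annuli does use it, and we do not know the answer in general.
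\end{remark}

\end{document}
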